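\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=14cm]{geometry}
\usepackage{hyperref}

\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{definition*}{Definition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\modu}{mod}

\title{Parabolic Components in One-Parameter Families of Polynomials}
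\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that in any holomorphic one-parameter family of polynomials with a single active critical point, every parabolic or hyperbolic component of the connected locus has locally connected boundary. The boundary is a Jordan curve when the parameter space is a disk or the plane and the component is relatively compact. The degree, the periods and the multiplicity of the critical point are arbitrary. In particular local connectivity holds in the cubic slices $Per_n(e^{2\pi ip/q})$ for every period $n$, where the case $n=1$ is due to R.~Zhang.
\end{abstract}

\tableofcontents

\section{Introduction}
Let $(f_a)_{a\in\Lambda}$ be a holomorphic family of polynomials of degree $d\geq2$, parametrized by a connected Riemann surface $\Lambda$. We write $J_a$ and $K_a$ for the Julia set and the filled Julia set of $f_a$, and
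\[\cC=\{a\in\Lambda;\ J_a\text{ is connected}\}\]
for the connected locus. The motivating examples are Milnor's cubic slices $Per_n(\lambda)$, the closures of the sets of monic centered cubic polynomials having a cycle of period $n$ and multiplier $\lambda$. For these, $\Lambda$ is the normalization of an irreducible component. When $n=1$ one may also use the plane of the maps $z^3+az^2+\lambda z$.

Faught \cite{Faught} and Roesch \cite{Roesch1} showed that the bounded hyperbolic components of $Per_1(0)$ are Jordan domains, and the holomorphic motion of Petersen--Tan \cite{PT} transfers this to $|\lambda|<1$. X.~Wang \cite{Wang} obtained the same conclusion in $Per_n(0)$ for all $n$. For hyperbolic components in higher dimension see \cite{CWY,GWW}. In the parabolic setting the closest results are those of R.~Zhang, who treated $\lambda=1$ in \cite{Z1} and then all roots of unity:

\begin{theorem*}[\cite{Z1,Z2}]
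If $\lambda$ is a root of unity, the parabolic components of the family $z^3+az^2+\lambda z$ are Jordan domains.
\end{theorem*}

These proofs use explicit parametrizations of the components and parameter rays, both specific to the family. We know of no such result for a parabolic cycle of period $n\geq2$. Here we treat all periods and all degrees at once.

\begin{definition*}[geometrically finite components]
A component $\cU$ of $\inte\cC$ is \textbf{geometrically finite} if, for every $a\in\cU$, each critical point of $f_a$ is preperiodic or lies in an attracting or parabolic basin.
\end{definition*}

It is enough to check this on a non-empty open subset of $\cU$. Indeed, critical relations persist by analytic continuation, while a critical point in an attracting or parabolic basin stays in the Fatou set by \cite{MSS} and keeps converging to a cycle by Vitali's theorem. Hyperbolic components contained in $\cC$ are geometrically finite. So are \textbf{parabolic components}, those where the critical points are attracted by parabolic cycles, whether of adjacent, bitransitive or capture type.

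A critical point $c(a)$ depending holomorphically on $a$ is \textbf{passive} at $a_0$ if the functions $a\mapsto f_a^n(c(a))$ form a normal family near $a_0$, and \textbf{active} otherwise. Consider the parameters near which the critical points are given by pairwise distinct holomorphic functions, all passive except possibly one. They form an open set, whose complement we denote by $\cM$. We say that the family has a \textbf{single active critical point} if $\cM$ is countable. Our main result is

\begin{thmx}\label{thm.A}
Let $\cU$ be a geometrically finite component. Suppose that the family has a single active critical point or, more generally, that $\cM\cap\partial\cU$ is totally disconnected. Then $\partial\cU$ is locally connected, and near each of its boundary points $\cU$ coincides with a finite union of disjoint Jordan domains. If moreover $\Lambda$ is $\C$ or $\mathbb D$ and $\cU$ is relatively compact, then $\partial\cU$ is a Jordan curve.
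\end{thmx}

\begin{thmx}\label{thm.B}
For every $n\geq1$ and every root of unity $\lambda$, the boundary of each parabolic component of $Per_n(\lambda)$ is locally connected. More generally, Theorem \ref{thm.A} applies to every geometrically finite component of any family of degree $d$ in which all but countably many maps have $d-2$ distinct bounded cycles that are attracting or parabolic.
\end{thmx}

Both theorems come from a local statement which needs no hypothesis on the family. We denote by $\cB$ the bifurcation locus.

\begin{thmx}\label{thm.C}
There is a countable set $\cE\subset\Lambda$ with the following property. If $\cU$ is geometrically finite, every $a_0\in\partial\cU\setminus(\cE\cup\cM)$ has arbitrarily small neighborhoods whose boundaries meet $\partial\cU$ in finite sets. If all attracting cycles of the maps in $\cU$ have constant multiplier (for instance if there are none), these boundaries can be chosen to meet $\cB$ in finite sets.
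\end{thmx}

Local connectivity cannot be upgraded to the Jordan property for arbitrary $\Lambda$. The map $z-\frac{1+1/s}{2}z^2+\frac{1}{3s}z^3$, $s\in\C^*$, is conjugate to $z^3+az^2+z$ with $a^2=\frac34(s+2+1/s)$. By \cite{Z1}, the interval $(0,\sqrt3\,]$ of the $a$-plane lies in a parabolic component. So in the $s$-plane there is a bounded parabolic component whose closure contains the unit circle. It omits $s=0$, hence is not a Jordan domain.

We do not know whether the hypothesis on $\cM$ can be removed from Theorem \ref{thm.A}. The proof shows that in every family $\partial\cU$ is locally connected outside $\cM$. What remains open is the behavior along a non-trivial continuum of $\partial\cU$ on which two critical points are active simultaneously.

Here is the plan. A continuum cannot fail to be locally connected at only countably many points. So in Section \ref{sec.para} we may discard countably many parameters, among them the Misiurewicz parabolic and double parabolic ones which are studied individually in \cite{Z1,Z2}. In Section \ref{sec.puzzle} we use the theorem of Roesch--Yin \cite{RY} to place an iterate of the active critical point on the boundary of a periodic Fatou component, and we construct puzzles around it. Section \ref{sec.loc} shows that the corresponding parameter neighborhoods shrink. The recurrent case rests on the rigidity of complex box mappings, due to Kozlovski--van Strien \cite{KvS} and Clark--Drach--Kozlovski--van Strien \cite{CDKvS}. Since an arbitrary family need not contain the quasiconformal deformations of its members, we pass to the parameter space by the identity principle. This follows the idea by which Douady--Hubbard \cite{DH} show that the fibers of a straightening map are analytic sets. Theorems \ref{thm.A}, \ref{thm.B} and \ref{thm.C} are proved in Subsection \ref{sub.global}.

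\section{Parameters on the boundary of a component}\label{sec.para}

\subsection{Exceptional parameters}
Let $\cE$ be the set of parameters $a_0$ at which one of the following happens:
\begin{itemize}
\item $f'_{a}$, or $f_a^m-f_a^n$ for some $m>n\geq0$, has fewer distinct roots at $a_0$ than at nearby parameters;
\item a relation $f_a^m(c(a))=f_a^n(c'(a))$ between critical points (possibly $c=c'$) holds at $a_0$, but not identically near $a_0$.
\end{itemize}
The set $\cE$ is countable, because each condition is given by countably many non-trivial analytic equations.

If $a_0\notin\cE$, every critical or preperiodic point $x$ of $f_{a_0}$ has a holomorphic continuation $x(a)$, with constant multiplicity as a root. In particular a parabolic point stays parabolic, with the same multiplier and the same number of petals. The multiplicity of $x$ as a root of $f_a^m-f_a^n$ is the local degree of $f_a^n$ at $x$ times the multiplicity of the periodic point $f_a^n(x)$. Neither factor can increase under perturbation, so this local degree is constant too.

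The next lemma is standard; compare the stability of repelling petals in \cite{Z1}. Uniform convergence always refers to the spherical metric.

\begin{lemma}\label{lem.stab}
Let $a_0\notin\cE$, $f=f_{a_0}$, and let $D$ be a small disk around $a_0$.
\begin{enumerate}
\item Let $\xi$ be $\infty$, or an attracting or parabolic periodic point of $f$. The set of $(a,z)\in D\times\C$ such that $z$ lies in the basin of the cycle of $\xi(a)$ is open. In particular a critical point lying in this basin is passive. If $C$ is a compact subset of the basin of $f$, then $f_a^n(z')\to f^n(z)$ as $(a,z')\to(a_0,z)$, uniformly in $z\in C$ and $n\geq0$.
\item Suppose $a_0\in\cC$, and let $R$ be an external ray of $f$ landing at an iterated preimage $x$ of a repelling or parabolic periodic point. For $a$ near $a_0$ there is a path from $\infty$ to $x(a)$ in the basin of infinity of $f_a$, which tends uniformly to $R$ as $a\to a_0$.
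\end{enumerate}
\end{lemma}
\begin{proof}
1. Only the parabolic case needs comment. An iterate of $f_a$ has the form $z+A(a)(z-\xi(a))^{\nu+1}+\cdots$ with $A(a_0)\neq0$. In the coordinate $w=-1/(\nu A(a)(z-\xi(a))^\nu)$ it reads $w\mapsto w+1+O(|w|^{-1/\nu})$, uniformly in $a$. So for a large $M$ independent of $a$, the set $\{\operatorname{Re}w>M\}$ is a union of $\nu$ attracting petals. They vary continuously, and on them the iterates converge to $\xi(a)$ uniformly in $(a,z)$. Every compact subset of the basin enters these petals in finite time.

2. Suppose first that $x$ is periodic. Then $R$ is periodic \cite[\S18]{Milnor}, and a tail of $R$ is the union of the images of a compact arc $I$ under the iterates of a local inverse branch $\psi$ fixing $x$. We may take $I$ in a linearizing disk or in a repelling petal $\{\operatorname{Re}w<-M\}$. Modify $I$ slightly to an arc $I_a$ whose endpoints are related by the corresponding branch $\psi_a$. Then $\bigcup_n\psi_a^n(I_a)$ is a tail of the required path.

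If $x$ is preperiodic, choose $n$ with $f^n(x)$ periodic. Since the local degree is constant, $f_a^n(z)-f_a^n(x(a))$ is a fixed power of a local coordinate at $x(a)$ depending holomorphically on $a$. So the tail at $f_a^n(x(a))$ can be lifted. In both cases the rest of $R$ is compact in the basin of infinity, and we join it to the new tail by a short segment.
\end{proof}

\subsection{Active and passive critical points}
From now until Subsection \ref{sub.global}, $\cU$ is a geometrically finite component and
\[a_0\in\partial\cU\setminus(\cE\cup\cM).\]
We write $f,J,K$ for $f_{a_0},J_{a_0},K_{a_0}$. Note that $K$ is connected. The letter $D$ denotes a round disk centered at $a_0$ in a local coordinate, which will be shrunk finitely many times.

A passive critical point with bounded orbit at one parameter has bounded orbit at nearby parameters. So some critical point is active at each point of $\partial\cU\cap D$. Hence exactly one critical point $c$ is active at $a_0$, the others are passive on $D$, the set $\cB\cap D$ is the activity locus of $c$, and $\partial\cU\cap D\subset\cB$. Put
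\[c_n(a)=f_a^n(c(a)),\qquad c_n=c_n(a_0).\]
The sets $K_a$ are locally uniformly bounded. Since $c$ is active, Montel's theorem gives
\begin{equation}\label{eq.active}
\text{there exists } a\in D \text{ such that } c(a)\notin K_a .
\end{equation}

\begin{lemma}\label{lem.passive}
\begin{enumerate}
\item The orbit $(c_n)$ is infinite, does not meet the orbit of any other critical point, and is not contained in an attracting or parabolic basin.
\item Every other critical point $c'$ is either preperiodic for all $a\in D$, or lies in an attracting or parabolic basin of $f$.
\end{enumerate}
\end{lemma}
\begin{proof}
1. A critical relation at $a_0$ persists because $a_0\notin\cE$, and would make $c$ passive. The last assertion follows from Lemma \ref{lem.stab}.

2. Suppose that $c'$ is not persistently preperiodic. Then it is preperiodic for only countably many $a\in D$, and not for $a_0$. For the remaining $a\in\cU\cap D$ it lies in an attracting or parabolic basin. So for some $r$ the sequence $f_a^{rn}(c'(a))$ converges to an attracting or parabolic point for uncountably many $a$. By Vitali's theorem it converges on $D$ to a holomorphic fixed point $\xi(a)$ of $f_a^r$. Let $\rho(a)$ be its multiplier.

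If $|\rho(a)|>1$, then $c'(a)$ is preperiodic. Hence $|\rho|\leq1$ on $D$. By the maximum principle, either $|\rho|<1$, or $\rho$ is constant and is then a root of unity. An infinite orbit converging to an attracting or parabolic cycle lies in its basin.
\end{proof}

Let $\Pi$ be the closure of the union of the $f$-orbits of the passive critical points, these points included. By Lemma \ref{lem.passive}, $\Pi\cap J$ is a finite set of preperiodic points and $\Pi$ meets only finitely many Fatou components. By Lemma \ref{lem.stab}, the passive critical orbits of $f_a$ stay in any given neighborhood of $\Pi$ when $a$ is close enough to $a_0$.

\begin{proposition}\label{prop.dicho}
One of the following holds.
\begin{enumerate}
\item[(I)] There are $p\geq1$, a bounded attracting or parabolic Fatou component $B=f^p(B)$, a point $b\in B$ and parameters $a_j\to a_0$, such that $c_p(a_j)$ and $b$ lie in the same bounded Fatou component of $f_{a_j}$.
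\item[(II)] After shrinking $D$, the set $\partial\cU\cap D$ is contained in a finite union of sets $\{|\rho_i|=1\}$. Each $\rho_i$ is a non-constant holomorphic function on $D$, the multiplier of a periodic point which is attracting at some parameters of $\cU$.
\end{enumerate}
\end{proposition}
\begin{proof}
The family is $J$-stable on $\cU$ (\cite{MSS}, \cite[Theorem 4.2]{McM}). So the preperiods and periods of the Fatou components containing critical points do not change on $\cU$. Choose $p$ such that, for all $a\in\cU$, the map $f_a^p$ sends each of these components to a component fixed by $f_a^p$. Let $\zeta_i(a)$ be the fixed points of $f_a^p$, holomorphic on $D$, and let $\rho_i(a)$ be their multipliers.

For $a\in(\cU\cap D)\setminus\cE$ the point $c(a)$ is not preperiodic. Hence $c_p(a)$ lies in the immediate basin of some $\zeta_i(a)$, with $|\rho_i(a)|<1$ or $\rho_i(a)=1$. We say that $a$ has index $i$. Shrink $D$ so that every index which occurs does so arbitrarily close to $a_0$.

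Suppose that $|\rho_i(a_0)|<1$ or $\rho_i\equiv1$ for one of these indices. Take the point $\zeta_i(a_0)$ in the first case, and one point in each attracting petal in the second. For $a$ near $a_0$, each component of the immediate basin of $\zeta_i(a)$ contains one of these points. Passing to a subsequence gives (I).

Otherwise $|\rho_i(a_0)|=1$ and $\rho_i\not\equiv1$ for all occurring indices. As $a_0\notin\cE$, we may assume $\rho_i\neq0,1$ on $D$. Then $|\rho_i|<1$ at the parameters of index $i$. So $\rho_i$ is non-constant, and $\zeta_i(a_0)$ is neither attracting nor parabolic. Let $a\in\partial\cU\cap D$. Then $|\rho_i(a)|\leq1$ for some occurring $i$. If $|\rho_i(a)|<1$, the cycle of $\zeta_i(a)$ attracts a critical point with infinite orbit. Each passive critical point is preperiodic or attracted by a different cycle, by Lemmas \ref{lem.stab} and \ref{lem.passive}. So the attracted point is $c(a)$, and $c$ is passive at $a$. This contradicts $a\in\partial\cU$, and proves (II).
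\end{proof}

In case (II), small circles around $a_0$ meet $\partial\cU$ in finite sets. \emph{We assume (I) until Subsection \ref{sub.global}.} We put $g=f^p$ and denote by $\zeta\in\ov B$ the fixed point of $g$ which attracts $B$.

\section{Curves and puzzles}\label{sec.puzzle}

\subsection{Locating the active critical point}
We use the following description of $K$ as seen from $B$.

\begin{theorem}[Roesch--Yin \cite{RY}]\label{thm.RY}
Let $B$ be a bounded periodic attracting or parabolic Fatou component of a polynomial with connected filled Julia set $K$. Then $\partial B$ is a Jordan curve, and $K\setminus B$ is a disjoint union of connected sets $L_x$, $x\in\partial B$, called limbs, with $L_x\cap\ov B=\{x\}$. If $L_x\neq\{x\}$, two external rays land at $x$ and separate $L_x\setminus\{x\}$ from $B$.
\end{theorem}

We recall some standard consequences. A Riemann map conjugates $g|_{\ov B}$ to a Blaschke product of degree $\delta\geq2$ whose Julia set is the unit circle. So $g|_{\partial B}$ is topologically conjugate to $z\mapsto z^\delta$ on the circle. By the snail lemma \cite[\S16]{Milnor}, each periodic point of $\partial B$ is repelling or parabolic.

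\begin{lemma}\label{lem.limb}
If $L_x\neq\{x\}$, then $x$ is preperiodic or its orbit contains a critical point.
\end{lemma}
\begin{proof}
Suppose neither holds, and take two rays landing at $x$. Their images under $g^n$ are two distinct rays landing at $g^n(x)$. Let $S_n$ be the sector between them which does not contain $B$, and $t_n\in(0,1)$ the length of its interval of angles. Near $g^n(x)$ the map $g$ is an orientation preserving homeomorphism which sends the side of $B$ to the side of $B$. Hence $t_{n+1}\equiv d^pt_n \pmod 1$. The sectors are pairwise disjoint, so $t_n\to0$. But then $t_{n+1}=d^pt_n$ for large $n$, a contradiction.
\end{proof}

\begin{proposition}\label{prop.locate}
There is $k\geq1$ such that $y:=c_k$ belongs to $\partial B$. Moreover $L_y=\{y\}$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem.passive}, $c_p\in K\setminus B$, so $c_p\in L_x$ for some $x\in\partial B$. If $c_p=x$, take $k=p$. Otherwise two rays landing at $x$ separate $c_p$ from $b$.

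Suppose that $x$ is preperiodic. By Lemma \ref{lem.stab}, for $a$ near $a_0$ the points $c_p(a)$ and $b$ are separated by a closed curve which lies in the basin of infinity of $f_a$, except for the point $x(a)\in J_a$. For $a=a_j$ this contradicts (I).

So by Lemma \ref{lem.limb} the orbit of $x$ contains a critical point, which lies in $J$ and is not preperiodic. By Lemma \ref{lem.passive} it is $c_0$, and this gives $k$. The last assertion follows from Lemmas \ref{lem.passive} and \ref{lem.limb}.
\end{proof}

\subsection{Admissible curves}
Since $\partial B$ contains infinitely many periodic points, we can choose a repelling one $\beta\in\partial B\setminus\Pi$. No iterated preimage of $\beta$ is critical. Let $q$ be a multiple of $p$ such that $f^q$ fixes $\beta$ and an external ray landing at $\beta$ \cite[\S18]{Milnor}. Let $\psi$ be the inverse branch of $f^q$ fixing $\beta$, defined on a linearizing disk.

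The point corresponding to $\beta$ in the Blaschke model is repelling. Linearizing there, we find an arc in $B$ which lands at $\beta$ and is mapped into itself by $\psi$. Together with $\beta$ and a tail of the external ray, it forms a small compact arc
\[\tau=\{\beta\}\cup\bigcup_{n\geq0}\psi^n(I),\]
where $I$ is the union of a compact arc in $B$ and a compact arc in the basin of infinity.

Let $\cA$ be the union of the basin of infinity and of all iterated preimages of $B$. Let $T_\infty\subset\hat\C$ be a small closed disk around $\infty$. Let $T\subset B\cup\{\zeta\}$ be a closed attracting disk or petal at $\zeta$, with $g(T)\subset T$, which every compact subset of $B$ eventually enters. Define
\[Z=\ov{\bigcup_{n\geq0}f^n(\Pi\cup\tau\cup T\cup T_\infty)}\subset\hat\C.\]
The compact set $Z$ has the following properties:
\begin{itemize}
\item $f(Z)\subset Z$, and every compact subset of $\cA$ is mapped into $Z$ by some iterate;
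\item $Z\cap J$ is a finite set of preperiodic points, and $Z$ meets only finitely many Fatou components.
\end{itemize}
For the second property, note that the orbit of $I$ accumulates only at $\infty$ and on the cycle of $\zeta$. In particular no $c_n$ belongs to $Z$.

\begin{definition}
A Jordan curve $\sigma\subset\C$ is \textbf{admissible} if $\sigma\setminus\cA$ is finite and non-empty, and for each $x\in\sigma\setminus\cA$ there is $n$ such that $f^n(x)=\beta$ and $f^n$ maps a neighborhood of $x$ in $\sigma$ into $\tau$. The bounded domain enclosed by $\sigma$ is an \textbf{admissible disk}.
\end{definition}

If $\sigma$ is admissible, then $f^m(\sigma)\subset Z$ for all large $m$, and $\sigma$ contains no $c_n$. So if $Q$ is an admissible disk with $\ov Q\cap Z=\emptyset$, its boundary contains no critical value of any iterate. Every component of $f^{-n}(Q)$ is then an admissible disk.

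\begin{lemma}\label{lem.cut}
For every $x\in\partial B$ there are admissible disks $Q_n\supset L_x$ whose closures decrease to $L_x$. A bounded Fatou component other than $B$ meets only one limb. The points $c_0$ and $c_1$ lie in arbitrarily small admissible disks.
\end{lemma}
\begin{proof}
Choose iterated preimages $x_n^\pm\in\partial B\setminus\{x\}$ of $\beta$ under $f^q$, converging monotonically to $x$ from the two sides. Pull $\tau$ back univalently to $x_n^\pm$. We get the end of an external ray $R_n^\pm$ and the end of an arc in $B$. Join the two internal ends to form a crosscut $\gamma_n$ of $B$. Since $B$ is a Jordan domain, we can arrange that the regions cut off on the side of $x$ are nested and have diameters tending to $0$.

Let $Q_n$ be the domain containing $x$ bounded by $\ov{\gamma_n}$, by arcs of $R_n^\pm$ and by an arc of the equipotential of level $1/n$. It is an admissible disk, and $\partial Q_n\cap K\subset B\cup\{x_n^\pm\}$. A limb $L_{x'}$ with $x'\neq x_n^\pm$ is connected and avoids $\partial Q_n$. So it lies in $Q_n$ if $x'$ is in the short arc between $x_n^-$ and $x_n^+$, and it avoids $\ov{Q_n}$ otherwise. A point of $B$ or of the basin of infinity lies in only finitely many $\ov{Q_n}$. Hence $\bigcap\ov{Q_n}=L_x$.

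A Fatou component other than $B$ which meets $L_x$ lies in every $Q_n$, hence in $L_x$. For the last assertion take $x=y$, use $L_y=\{y\}$, and pull back by $f^k$ and $f^{k-1}$.
\end{proof}

\begin{lemma}\label{lem.motion}
Let $\sigma$ be admissible. After shrinking $D$ there is a holomorphic motion $h_a$ of $\C$ over $D$, based at $a_0$ and equal to the identity near $\infty$, such that:
\begin{enumerate}
\item $f_a^n\circ h_a\to f^n$ as $a\to a_0$, uniformly on $\sigma$ and in $n\geq0$;
\item $h_a(\sigma\setminus\cA)$ consists of preperiodic points, and $h_a(\sigma)$ meets the basin of infinity;
\item for each $n$, the set $\{a\in\cB\cap D;\ c_n(a)\in h_a(\sigma)\}$ has no accumulation point in $D$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\psi_a$ be the continuation of $\psi$. Let $\kappa_a$ be a linearizing coordinate, holomorphic in $a$, with $\kappa_a\circ\psi_a=\rho(a)\kappa_a$. Put
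\[s(a)=\frac{\log(\rho(a)/\rho(a_0))}{\log|\rho(a_0)|},\qquad e_a=\kappa_a^{-1}\circ\big(\kappa_{a_0}\,|\kappa_{a_0}|^{s(a)}\big).\]
For $D$ small, $e_a$ is a holomorphic motion of a neighborhood of $\tau$. It is smooth away from $\beta$ and satisfies $e_a\circ\psi=\psi_a\circ e_a$. Thus $e_a(\tau\setminus\{\beta\})=\bigcup_n\psi_a^n(e_a(I))$. By Lemma \ref{lem.stab} applied to $I$, this set lies in the basins of $\infty$ and of the cycle of $\zeta(a)$, and $f_a^n\circ e_a\to f^n$ uniformly on $\tau$ and in $n$.

For $x\in\sigma\setminus\cA$ with $f^n(x)=\beta$, lift $e_a$ by the locally univalent maps $f^n$ and $f_a^n$ to a motion $e_a^x$ of a small disk around $x$. Take these disks disjoint. Let $\chi_x$ be a smooth function with compact support in the disk, equal to $1$ near $x$, and set
\[h_a=\mathrm{id}+\sum_x\chi_x\cdot(e_a^x-\mathrm{id}).\]
Near $x$ this is $e^x_a$, and elsewhere it is $C^1$-close to the identity if $D$ is small. So $h_a$ is a local homeomorphism equal to the identity near $\infty$, hence a homeomorphism.

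Outside small neighborhoods of the points $x$, the curve $\sigma$ is a compact subset of $\cA$, to which Lemma \ref{lem.stab} applies. This proves 1 and 2. It also shows that $h_a(\sigma\cap\cA)$ lies in the basins of $\infty$ and of the cycle of $\zeta(a)$. If $c_n(a)$ belongs to this set, then $a\notin\cB$. Finally, the finitely many equations $c_n(a)=h_a(x)$ are holomorphic and fail at $a_0$. This proves 3.
\end{proof}

For an admissible disk $Q$ we write $Q_a=h_a(Q)$, where $h_a$ is the motion associated with $\partial Q$.

\subsection{Dynamical puzzles}\label{sub.dyn}
In this subsection and the next we assume that $c_0$ is \textbf{recurrent}, that is, $c_0\in\ov{\{c_n;\ n\geq1\}}$. We first construct a disk whose boundary never comes back near it. Compare the nice domains of \cite{KvS} and the nice couples of \cite{RL}.

\begin{lemma}\label{lem.nice}
There is an admissible disk $V\ni c_0$ such that $\ov V$ is disjoint from $Z$ and from the closure of $\bigcup_{j\geq1}f^j(\partial V)$.
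\end{lemma}
\begin{proof}
Take an admissible disk $Q\ni c_0$ with $\ov Q\cap Z=\emptyset$, and $m$ with $f^m(\partial Q)\subset Z$. As $c_0$ is not periodic, there is an admissible disk $N\ni c_0$ such that $\ov N\cap Z=\emptyset$ and $f^j(\ov N)\cap\ov N=\emptyset$ for $1\leq j<m$. By recurrence there is $n$ with $c_n\in Q$ and $f^n(\partial N)\subset Z$.

Let $V$ be the component of $f^{-n}(Q)$ containing $c_0$. It is admissible and avoids $\partial N$, so $V\subset N$. For $1\leq j<m$ we have $f^j(\partial V)\subset f^j(\ov N)$. For $j\geq m$ we have $f^j(\partial V)\subset f^{-n}(Z)$. These finitely many compact sets are disjoint from $\ov V$.
\end{proof}

Let $0=n_0<n_1<n_2<\cdots$ be the times $n$ with $c_n\in V$. Choose a Jordan domain $V^+\supset\ov V$ close to $V$. By Lemma \ref{lem.motion} we can shrink $D$ so that, for all $a\in D$,
\begin{enumerate}
\item[(N1)] $c(a)$ and $c_{n_1}(a)$ belong to $V_a$, and $\ov{V_a}\subset V^+$;
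\item[(N2)] $V^+$ avoids the passive critical orbits, the curves $f_a^j(\partial V_a)$ for $j\geq1$, and the points $c_j(a)$ for $0<j<n_1$.
\end{enumerate}
Let $F_a:U_a\to V_a$ be the first return map of $f_a$ to $V_a$. We drop the index when $a=a_0$. Let $\ell$ be the local degree of $f$ at $c_0$.

\begin{lemma}\label{lem.box}
For $a\in D$, the components of $U_a$ are Jordan domains with pairwise disjoint closures. On each component $W$ the map $F_a$ is a proper map onto $V_a$. It extends to a proper map $f_a^n:W^+\to V^+$, where $\ov W\subset W^+\subset V_a$. This extension is univalent unless $c(a)\in W$, in which case it has degree $\ell$ and $c(a)$ is its only critical point.
\end{lemma}
\begin{proof}
Let $z\in U_a$ have return time $n$. Let $W\subset W^+$ be the components of $f_a^{-n}(V_a)$ and $f_a^{-n}(V^+)$ containing $z$. By (N2), $f_a^j(W^+)$ avoids $\partial V_a$ for $0\leq j<n$. Hence $W^+\subset V_a$, and $f_a^j(W^+)\cap\ov{V_a}=\emptyset$ for $0<j<n$. So the points of $W$ have return time $n$, while those of $\partial W$ never return. Thus $W$ is a component of $U_a$.

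By (N2), the only possible critical point of $f_a^n$ in $W^+$ is $c(a)$. If $c(a)\in W^+$, then (N1) and (N2) force $n=n_1$, so the critical value lies in $V_a$. In all cases $W^+\cap f_a^{-n}(V_a)$ is a single Jordan domain, namely $W$.

Finally, an orbit meets $\partial V_a$ at most once. So two components with a common boundary point have the same return time and the same $W^+$, and they coincide.
\end{proof}

\begin{lemma}\label{lem.H}
There is a holomorphic motion $H_a$ of $\C$ over $D$ such that $H_a(V)=V_a$, $H_a(U)=U_a$, and $F_a\circ H_a=H_a\circ F$ on the boundary of each component of $U$.
\end{lemma}
\begin{proof}
Let $h_a$ be the motion associated with $\partial V$. Fix $w\in\partial V$ and $n\geq1$, and consider the solutions of
\[f_a^n(z)=h_a(w),\qquad z\in V_a,\qquad f_a^j(z)\notin V_a\quad(0<j<n).\]
As $w$ varies, these are exactly the boundary points of the components of $U_a$ with return time $n$. They are simple roots by Lemma \ref{lem.box}. By (N2), a root of the equation never satisfies $f_a^j(z)\in\partial V_a$ with $0\leq j<n$. So the side conditions are both open and closed, and the solutions form finitely many disjoint holomorphic graphs over $D$.

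Graphs belonging to different pairs $(w,n)$ are disjoint. Together with $h_a|_{\C\setminus V}$ they define a holomorphic motion, which we extend to $\C$ by S{\l}odkowski's theorem \cite{Sl}. It matches the boundaries of the components of $U$ with those of $U_a$, hence also the components themselves.
\end{proof}

Put $U_a^j=F_a^{-j}(V_a)$. Its components are the \textbf{puzzle pieces} of depth $j$. The non-escaping set of $F_a$ is $K(F_a)=\bigcap_jU_a^j$.

\subsection{Parameter puzzles}
For $j\geq1$, let $\cP_j$ be the component containing $a_0$ of
\[\{a\in D;\ c_{n_j}(a)\in V_a\},\]
and put $X=\bigcap_j\cP_j$. Note that $\cP_1=D$.

\begin{lemma}\label{lem.para}
For $a\in\cP_j$, the first $j$ return times of $c(a)$ to $V_a$ are $n_1,\dots,n_j$. The domain $\cP_j$ is simply connected, and $D\cap\ov{\cP_{j+1}}\subset\cP_j$.
\end{lemma}
\begin{proof}
On $\cP_j$ we have $c_n(a)\notin\partial V_a$ for $n\leq n_j$, by (N2). Since $\cP_j$ is connected, this gives the first assertion and the inclusion $\cP_{j+1}\subset\cP_j$. If $a\in D\cap\partial\cP_j$, then $c_{n_j}(a)\in\partial V_a$. Hence $c_{n_{j+1}}(a)\notin V^+$ and $a\notin\ov{\cP_{j+1}}$.

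Let $\gamma\subset\cP_j$ be a Jordan curve. For $w\in\C\setminus V$, the function $c_{n_j}(a)-h_a(w)$ does not vanish on $\gamma$. Its winding number along $\gamma$ is therefore independent of $w$, and it is zero for large $w$. So none of these functions vanishes inside $\gamma$, and the inside of $\gamma$ lies in $\cP_j$.
\end{proof}

\begin{lemma}\label{lem.pull}
For each $j\geq1$ there is a holomorphic motion $H_a^j$ of $\C$ over $\cP_j$ such that $H_a^j=H_a$ outside $U$, $H_a^j(U^j)=U_a^j$, and $F_a\circ H_a^j=H_a^j\circ F$ on $U\setminus U^j$. If $a\in X$, then for every $i\geq0$ the map $H_a^j$ sends the piece of depth $j$ containing $F^i(c_0)$ to the piece containing $F_a^i(c(a))$.
\end{lemma}
\begin{proof}
Start with $H^1=H$, and suppose that $H^j$ has been constructed. For $a\in\cP_{j+1}$, the critical value of $F_a$ lies in $U_a^j$. Let $z\in W\setminus U^{j+1}$, where $W$ is a component of $U$. The equation
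\[F_a(z')=H_a^j(F(z)),\qquad z'\in H_a(W),\]
has only simple roots. So the root $z'=z$ at $a_0$ continues holomorphically over the simply connected domain $\cP_{j+1}$.

These graphs are pairwise disjoint and fill $U_a\setminus U_a^{j+1}$. Together with $H_a|_{\C\setminus U}$ they define a holomorphic motion of $\C\setminus U^{j+1}$. By uniqueness of continuation it agrees with $H_a^j$ outside $U^j$. Extend it to $\C$ by \cite{Sl} to obtain $H_a^{j+1}$.

For the last assertion, note that $(H_a^j)^{-1}(c_{n_i}(a))$ belongs to $U^j$ and depends continuously on $a\in\cP_{i+j}$. It therefore stays in one component of $U^j$.
\end{proof}

\section{Local connectivity of $\partial\cU$}\label{sec.loc}

\subsection{Non-recurrent case}
\begin{proposition}\label{prop.nonrec}
If $c_0$ is not recurrent, then $a_0$ has arbitrarily small neighborhoods whose boundaries meet $\cB$ in finite sets.
\end{proposition}
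\begin{proof}
Choose an admissible disk $N\ni c_0$ whose closure contains no $c_n$ with $n\geq1$, and choose $m$ with $f^m(\partial N)\subset Z$.

The point $y$ is not preperiodic and $g|_{\partial B}$ is conjugate to $z^\delta$. So the sequence $g^n(y)$ has infinitely many accumulation points. By Lemma \ref{lem.cut}, the compact set $Z'=Z\cup\{c_0,\dots,c_m\}$ meets only finitely many limbs. Choose an accumulation point $x$ with $L_x\cap Z'=\emptyset$. Take admissible disks $Q\ni x$ and $Q^+\supset\ov Q$ with $\ov{Q^+}\cap Z'=\emptyset$. Shrink $D$ so that, for all $a\in D$:
\begin{itemize}
\item $c(a)\in N_a$, and $\ov{Q_a}$ lies in a fixed compact subset of $Q^+$;
\item $Q^+$ avoids the passive critical orbits, the points $c_n(a)$ for $n\leq m$, and the curves $f_a^n(\partial N_a)$ for $n\geq m$.
\end{itemize}

There are infinitely many $n\geq2$ with $c_n\in Q$. For such an $n$, let $\mathbb W$ be the component containing $(a_0,c_1)$ of
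\[\{(a,z)\in D\times\C;\ f_a^{n-1}(z)\in Q^+\}.\]
We claim that the proper map $\mathbb W\to D\times Q^+$, $(a,z)\mapsto(a,f_a^{n-1}(z))$, is unbranched. Otherwise $f_a^i(z)=c(a)$ for some $(a,z)\in\mathbb W$ and some $0\leq i\leq n-2$. Then $c_{n-1-i}(a)\in Q^+$, so $n-1-i>m$. It follows that the image of $\mathbb W$ under $(a,z)\mapsto(a,f_a^i(z))$ avoids the set $\{(a,z);\ z\in\partial N_a\}$. But this image is connected and contains $(a,c(a))$ and $(a_0,c_{i+1})$, which lie on opposite sides of that set. This proves the claim.

As $D\times Q^+$ is simply connected, we obtain holomorphic maps $\phi_n:D\times Q^+\to\C$, univalent in the second variable, with
\[f_a^{n-1}(\phi_n(a,w))=w,\qquad\phi_n(a_0,c_n)=c_1.\]
They are locally uniformly bounded. Let $\xi$ be the limit of a subsequence. Any admissible curve around $c_1$ is mapped into $Z$ by $f^{n-1}$ for large $n$, so it encloses $\phi_n(a_0,Q^+)$. By Lemma \ref{lem.cut}, $\xi(a_0,\cdot)\equiv c_1$. Hurwitz's theorem, applied to the non-vanishing functions $\partial_w\phi_n$, gives $\partial_w\xi\equiv0$. Thus $\xi$ depends only on $a$. Taking for $w$ a preperiodic point of $\partial Q_a$ shows that $\xi(a)\in K_a$.

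By \eqref{eq.active}, $\xi(a)-c_1(a)$ is not identically zero. So it does not vanish on the circle $|a-a_0|=r$ if $r$ is small. For a large $n$ in the subsequence, we then have $c_1(a)\notin\phi_n(a,\ov{Q_a})$ on this circle. The set
\[\cN=\{a;\ |a-a_0|<r,\ c_1(a)\in\phi_n(a,Q_a)\}\]
is an open neighborhood of $a_0$, and $c_n(a)\in\partial Q_a$ for all $a\in\partial\cN$. By Lemma \ref{lem.motion}, $\partial\cN\cap\cB$ is finite.
\end{proof}

\subsection{Recurrent case}
We return to the setting of Subsection \ref{sub.dyn}. By Lemma \ref{lem.box}, each $F_a$ is a \emph{complex box mapping} in the sense of \cite{CDKvS}, with connected range and one critical point. We recall the relevant notions for such a map $F:U\to V$, whose critical point $c$ lies in $K(F)$.

The map $F$ is \emph{non-renormalizable} if the fiber of $c$, that is, the intersection of the puzzle pieces containing $c$, is not periodic. It is \emph{dynamically natural} if:
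\begin{enumerate}
\item[(a)] every component of $U$ contains a point which eventually leaves $U$;
\item[(b)] the points of $K(F)$ whose orbits avoid some puzzle piece containing $c$ form a set of zero area;
\item[(c)] for each $z\in K(F)$ we have $\limsup_n\modu(V\setminus\ov{W_n})>0$, where $W_n$ is the component of $U$ containing $F^n(z)$.
\end{enumerate}
Two such maps $F$ and $\tilde F$ are \emph{combinatorially equivalent} with respect to a homeomorphism $H$ if corresponding points of the critical orbits lie in corresponding puzzle pieces at every depth. The correspondence between pieces is defined by lifting curves in $\ov V\setminus U$ and their images under $H$. In particular, homeomorphisms $H^j$ with the properties listed in Lemma \ref{lem.pull} give a combinatorial equivalence.

\begin{theorem}[{\cite{KvS}, \cite[Theorem 6.1]{CDKvS}}]\label{thm.rigid}
Let $F:U\to V$ and $\tilde F:\tilde U\to\tilde V$ be non-renormalizable, dynamically natural complex box mappings.
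\begin{enumerate}
\item If every puzzle piece contains a non-empty open set disjoint from $K(F)$, then $F$ has no measurable invariant line field on $K(F)$.
\item Let $H:V\to\tilde V$ be a quasiconformal homeomorphism with $H(U)=\tilde U$ which conjugates $F$ to $\tilde F$ on the boundaries of the components of $U$. If $F$ and $\tilde F$ are combinatorially equivalent with respect to $H$, they are conjugate by a quasiconformal homeomorphism which agrees with $H$ on $V\setminus U$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem.natural}
For $a\in X$, the map $F_a$ is non-renormalizable and dynamically natural. Each puzzle piece contains an open disk disjoint from $K(F_a)$. For every $\varepsilon>0$, only finitely many components of $U_a$ have diameter larger than $\varepsilon$.
\end{lemma}
\begin{proof}
The fiber of $c_0$ for $F$ is connected. Its points return to $V$ infinitely often, so their $f$-orbits avoid $Z$. The fiber therefore meets no admissible curve, and by Lemma \ref{lem.cut} it equals $\{c_0\}$. Since $c_0$ is not periodic, for every $i\geq1$ the points $c_0$ and $F^i(c_0)$ lie in different pieces of some depth. By Lemma \ref{lem.pull} the same is true for $F_a$. So $F_a$ is non-renormalizable.

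Let $G_a$ be the Green function of $f_a$. Its maximum $M$ on $\ov{V_a}$ is positive by Lemma \ref{lem.motion}. Points of $V_a$ with $G_a>M/d$ never return to $V_a$. So there is a round disk $\Delta\subset V_a\setminus U_a$, and every puzzle piece contains a preimage of $\Delta$. This gives (a) and the second assertion. Condition (c) holds because, by Lemma \ref{lem.box},
\[\modu(V_a\setminus\ov W)\geq\modu(W^+\setminus\ov W)\geq\tfrac1\ell\modu(V^+\setminus\ov{V_a})\]
for every component $W$ of $U_a$.

We now use a standard distortion estimate. Let $\varphi:P^+\to V^+$ be a proper holomorphic map of degree at most $L$ from a bounded simply connected domain. Let $P$ be a component of $\varphi^{-1}(V_a)$. The hyperbolic diameter of $P$ in $P^+$ is bounded in terms of $L$, $V_a$ and $V^+$ \cite[Lemma 2.2]{CJY}. By the Schwarz lemma and Koebe's theorem, $P$ contains a round disk which is mapped into $\Delta$ and has radius at least $\kappa\diam P$. Here $\kappa>0$ depends only on $L$, $\Delta$, $V_a$ and $V^+$. Applied to the maps $W^+\to V^+$, this proves the last assertion, since the components $W$ are disjoint and lie in a bounded set.

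It remains to prove (b). Suppose that the orbit of $z\in K(F_a)$ avoids the piece of depth $m$ containing $c(a)$. Let $P_j$ be the piece of depth $j$ containing $z$. No piece of depth at least $m$ along the orbit of $z$ contains $c(a)$. Hence $F_a^j:P_j\to V_a$ has degree at most $\ell^m$ for all $j$. Let $W$ be the component of $U_a$ containing $F_a^j(z)$. Pulling $W^+$ back into $P_j$, we extend $F_a^{j+1}|_{P_{j+1}}$ to a proper map onto $V^+$ of degree at most $\ell^{m+1}$.

So $P_{j+1}$ contains a round disk of radius at least $\kappa\diam P_{j+1}$ which lies in $U_a^{j+1}\setminus U_a^{j+2}$. These disks are pairwise disjoint, so $\diam P_j\to0$. They are also disjoint from $K(F_a)$, so $z$ is not a density point of $K(F_a)$. Now (b) follows from the Lebesgue density theorem.
\end{proof}

\begin{lemma}\label{lem.discrete}
The set $X$ has no accumulation point in $D$.
\end{lemma}
\begin{proof}
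Let $\mu_a$ be the Beltrami coefficient of the motion $H_a$ of Lemma \ref{lem.H}. It depends holomorphically on $a\in D$. Spread it by the dynamics of the fixed map $F=F_{a_0}$:
\[\nu_a=\begin{cases}\mu_a&\text{on }\C\setminus U,\\ (F^j)^*\mu_a&\text{on }U^j\setminus U^{j+1},\ j\geq1,\\ 0&\text{on }K(F).\end{cases}\]
Then $\nu_a$ is holomorphic in $a\in D$, and $\|\nu_a\|_\infty\leq\|\mu_a\|_\infty<1$. Let $\Theta_a$ be the quasiconformal homeomorphism of $\C$ with coefficient $\nu_a$ which agrees with $H_a$ at two fixed points of $\C\setminus V$. By \cite{AB}, the function $a\mapsto\Theta_a(z)$ is holomorphic on $D$ for each $z$.

Let $a\in X$. By Lemmas \ref{lem.H}, \ref{lem.pull} and \ref{lem.natural}, Theorem \ref{thm.rigid} applies. It gives a quasiconformal conjugacy $\Psi:V\to V_a$ from $F$ to $F_a$ which equals $H_a$ on $V\setminus U$. Extend $\Psi$ by $H_a$ outside $V$. The maps $\Psi$ and $H_a$ send each component of $U$ onto the same component of $U_a$, and the diameters of these components tend to zero. So the extension is a homeomorphism of $\C$. By Rickman's gluing lemma \cite[Lemma 2]{DH}, it is quasiconformal and its Beltrami coefficient equals $\mu_a$ almost everywhere on $\C\setminus U$.

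This coefficient is $F$-invariant. By the first part of Theorem \ref{thm.rigid} it vanishes almost everywhere on $K(F)$. Hence it equals $\nu_a$, and $\Psi=\Theta_a$. A conjugacy sends $c_0$ to $c(a)$, so
\[\Theta_a(c_{n_j})=c_{n_j}(a)\qquad\text{for all }a\in X\text{ and }j\geq0.\]

Both sides are holomorphic in $a$ on the whole of $D$. If $X$ accumulates in $D$, they agree on $D$. For every $a\in D$ the points $c_{n_j}(a)$ then lie in the bounded set $\Theta_a(V)$, so $c(a)\in K_a$. This contradicts \eqref{eq.active}.
\end{proof}

\begin{proposition}\label{prop.rec}
If $c_0$ is recurrent, the domains $\cP_j$ shrink to $a_0$, and $\partial\cP_j\cap\cB$ is finite for all large $j$.
\end{proposition}
\begin{proof}
Suppose the nested domains $\cP_j$ do not shrink to $a_0$. Then every sufficiently small circle around $a_0$ meets all of them. By compactness and Lemma \ref{lem.para}, each such circle meets $X$. This contradicts Lemma \ref{lem.discrete}.

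So $\ov{\cP_j}\subset D$ for large $j$, and $c_{n_j}(a)\in\partial V_a$ on $\partial\cP_j$. Lemma \ref{lem.motion} completes the proof.
\end{proof}

\subsection{Proofs of the main theorems}\label{sub.global}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm.C}}]
In case (I) of Proposition \ref{prop.dicho}, apply Propositions \ref{prop.nonrec} and \ref{prop.rec} and recall that $\partial\cU\cap D\subset\cB$. In case (II), take small round disks centered at $a_0$. Case (II) does not occur if the multipliers of the attracting cycles are constant.
\end{proof}

From now on $D$ is an arbitrary round disk whose closure lies in a chart of $\Lambda$. The following use of the maximum principle is classical; it appears also in \cite{Z1,Z2}.

\begin{lemma}\label{lem.fill}
Every component $\Omega$ of $\cU\cap D$ is simply connected. If $\partial\Omega$ is locally connected, it is a Jordan curve.
\end{lemma}
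\begin{proof}
The maximum of $G_a$ over the critical points of $f_a$ is a non-negative continuous subharmonic function of $a$, which vanishes exactly on $\cC$. So the inside of a Jordan curve contained in $\cC\cap\ov D$ lies in $D\cap\inte\cC$. If it meets $\Omega$, it is contained in $\Omega$. This shows that $\Omega$ is simply connected.

If $\partial\Omega$ is locally connected, a Riemann map $\mathbb D\to\Omega$ extends continuously to $\ov{\mathbb D}$. Suppose that two radii land at the same point. Their images form a Jordan curve whose inside lies in $\Omega$. The Riemann map is then constant on one of the two arcs of $\partial\mathbb D$ between these radii, which is impossible.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm.A}}]
Let $D$ be centered at a point of $\partial\cU$ and so small that $\cU\not\subset D$. Put
\[Y=\partial D\cup(\partial\cU\cap\ov D).\]
The compact set $Y$ is connected. Otherwise some Jordan curve $\gamma\subset D\setminus Y$ would enclose a point of $\partial\cU$. If $\gamma\subset\cU$, this contradicts Lemma \ref{lem.fill}. If $\gamma\cap\cU=\emptyset$, then $\cU$ lies inside $\gamma$, contrary to the choice of $D$.

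Suppose that $Y$ is not locally connected. Then there are a closed round disk $N$ and pairwise distinct components $C_n$ of $Y\cap N$ which converge in the Hausdorff metric to a non-trivial continuum $C$ \cite[Chapter I]{Whyburn}. Since $\partial D\cap N$ is connected or empty, at most one $C_n$ meets $\partial D$. The others lie in $\partial\cU$, and so does $C$.

The set $\cM\cap\partial\cU$ is closed and totally disconnected. Hence $C$ has a non-trivial subcontinuum disjoint from $\cM$. As $\cE$ is countable, $C$ contains a point $a_0\notin\cE\cup\cM$. By Theorem \ref{thm.C}, $a_0$ has a neighborhood $\cN$, of diameter less than $\frac12\diam C$, such that $\partial\cN\cap\partial\cU$ is finite. For large $n$ the continuum $C_n$ meets both $\cN$ and its complement, so it meets $\partial\cN$. This is impossible because the $C_n$ are pairwise disjoint.

Thus $Y$ is locally connected, and so is its relatively open subset $\partial\cU\cap D$. This proves that $\partial\cU$ is locally connected.

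The components of $\cU\cap D$ are complementary components of the locally connected plane continuum $Y$. So their boundaries are locally connected, and only finitely many of them have diameter exceeding a given positive number \cite[Chapter VI]{Whyburn}. By Lemma \ref{lem.fill} they are Jordan domains. Each has a boundary point on $\partial D$, so only finitely many meet a smaller concentric disk. This gives the local description of $\cU$.

Finally, suppose that $\Lambda$ is $\C$ or $\mathbb D$ and that $\cU$ is relatively compact. Applying Lemma \ref{lem.fill} with a disk $D\supset\ov\cU$ shows that $\partial\cU$ is a Jordan curve.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm.B}}]
Let $a\notin\cE$ be such that $f_a$ has $d-2$ distinct bounded cycles that are attracting or parabolic. Each of them attracts a critical point, which is passive by Lemma \ref{lem.stab}. At most one of the $d-1$ critical points remains, so $a\notin\cM$. Hence $\cM$ is countable and Theorem \ref{thm.A} applies. The slices $Per_n(\lambda)$ are the case $d=3$.
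\end{proof}

\end{document}
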